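\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ft}{\mathfrak t}
\newcommand{\vac}{\mathbf 1}
\newcommand{\git}{/\!\!/}
\newcommand{\ham}{/\!\!/\!\!/}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title[Vacuum algebras and their associated varieties]{On vacuum algebras of quasi-lisse vertex algebras and their associated varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

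\begin{abstract}
We study three constructions attached to abelian currents in a simple, strongly finitely generated vertex operator algebra: (a) BRST reduction by a torus, (b) the vacuum algebra at negative level, and (c) simple current extensions of the parafermion algebra. We prove that (a) and (b) act on associated varieties by Hamiltonian reduction, in case (a) up to a finite bijection. Both therefore preserve the quasi-lisse property. No free field realization is assumed. This decides when a construction of $C_2$-cofinite vertex algebras proposed by Creutzig, Kanade, Linshaw and Ridout succeeds. For a quasi-lisse algebra with currents of negative rational level, the parafermion algebra has a $C_2$-cofinite simple current extension of CFT type if and only if the Hamiltonian reduction is a point. For affine vertex algebras of rank at least two at negative admissible levels this happens only for $\mathfrak{sl}(3)$ at levels $-\frac32,-\frac12$ and for $\mathfrak{sp}(2n)$ at level $-\frac12$. Subregular $W$-algebras, on the other hand, give a three-parameter family of $C_2$-cofinite irrational vertex operator algebras.
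\end{abstract}

\maketitle

\section{Introduction}

Vertex operator algebras which are $C_2$-cofinite but not rational are hard to find. The basic examples are the triplet algebras \cite{AM1} and the even part of symplectic fermions \cite{Ab}; for a recent example among $W$-algebras see \cite{AV}. Creutzig, Kanade, Linshaw and Ridout \cite[Section 1.4]{CKLR} proposed a general source of them. One takes the commutant of a Heisenberg subalgebra in a vertex algebra $V$ and extends it by infinitely many simple currents. Their main candidates for $V$ were the simple affine vertex algebras $V_k(\g)$, with $\g$ any simple Lie algebra and $k$ a negative admissible level. Auger, Creutzig and Ridout \cite{ACR} restated the proposal and conjectured that it works for $\mathfrak{sl}(2)$. In higher rank there are results at special levels, such as \cite{AMW}. The purpose of this paper is to decide when the construction works, for every $\g$ and more generally for every quasi-lisse $V$.

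Our starting point is an idea of Adamovi\'c and Milas \cite{AM2}. They placed $V_{-1}(\mathfrak{sl}(n))$ inside the tensor product of symplectic fermions with the vertex algebra of a negative definite lattice. Removing the lattice factor showed that the Heisenberg vacuum space is itself a vertex algebra, simpler than the original one. For their extension of $V_{-1}(\mathfrak{sl}(3))$ it is even $C_2$-cofinite. We remove the lattice factor from an arbitrary $V$ of negative level, by cancelling it against the opposite lattice, and we determine what happens to the associated variety.

We now describe the results. All vertex operator algebras are purely even and of CFT type, by which we mean $W=\bigoplus_{\Delta\in\frac12\Z_{\ge0}}W_\Delta$ with $W_0=\C\vac$. We say that $W$ is of \emph{finite type} if it is strongly finitely generated. Its associated variety is denoted by $X_W$, and $W$ is \emph{quasi-lisse} if it is of finite type and $X_W$ has finitely many symplectic leaves \cite{AK}.

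A \emph{Heisenberg subspace} is a subspace $\h\subset W_1$ with $L(1)\h=0$ and $\h(0)\h=0$, on which the form given by $h(1)h'=(h,h')\vac$ is nondegenerate. A subspace $\fa\subset\h$ is \emph{integral} if its zero modes are diagonalizable on $W$ and their weights generate a lattice $\Gamma$ with $\Gamma\otimes\C=\fa^*$. The torus $A=\Hom(\Gamma,\C^\times)$ then acts on $X_W$, with moment map $\mu(x)=x|_\fa$. We write
$$X_W\ham A=\mu^{-1}(0)\git A$$
for the Hamiltonian reduction, taken with its reduced structure. If $\fa$ is isotropic, the BRST reduction of $W$ is
\begin{equation}\label{defH}
H(W,\fa)=Z\Big/\sum_{n\ge1}\fa(-n)Z,\qquad Z=\{v\in W:\ \fa(n)v=0,\ n\ge0\}.
\end{equation}
This is the usual relative semi-infinite cohomology, but we only use \eqref{defH}.

\begin{theorem}\label{thmA}
Let $W$ be simple and of finite type, and let $\fa$ be an integral isotropic subspace of a Heisenberg subspace. Then $H=H(W,\fa)$ is a simple vertex operator algebra of finite type, and there is a finite bijective Poisson morphism
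$$X_W\ham A\longrightarrow X_H .$$
If $W$ is quasi-lisse, then so is $H$.
\end{theorem}

Next let $V$ be simple and of finite type. Let $\ft\subset V_1$ be an integral Heisenberg subspace, with weight lattice $Q$ and torus $T$. Put
$$K_\lambda=\{v\in V:\ h(n)v=\delta_{n,0}\lambda(h)v,\ h\in\ft,\ n\ge0\}\qquad(\lambda\in Q).$$
Then $K=K_0$ is the parafermion algebra. We say that $\ft$ has \emph{negative level} if the form induced on $Q$ is rational and negative definite. For an even sublattice $L\subset Q$ of finite index, the \emph{vacuum algebra} \cite{DL,Li1} is
$$\Omega_L=\bigoplus_{\lambda\in L}K_\lambda .$$
These are the extensions proposed in \cite{CKLR}. By a \emph{simple current extension} of $K$ we mean, more generally, any simple vertex operator algebra graded by an abelian group whose degree zero part is $K$, with the same conformal vector.

\begin{theorem}\label{thmB}
Assume that $\ft$ has negative level.
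\begin{itemize}
\item[(1)] $\Omega_L$ is simple and of finite type, and $X_{\Omega_L}\cong X_V\ham T$ as Poisson varieties.
\item[(2)] If $V$ is quasi-lisse, then so is $\Omega_L$, and the following are equivalent:
\begin{itemize}
\item[(a)] $X_V\ham T$ is a point;
\item[(b)] $\Omega_L$ is $C_2$-cofinite;
\item[(c)] some simple current extension of $K$ is $C_2$-cofinite.
\end{itemize}
\item[(3)] If $T$ acts nontrivially on $X_V$, then $\Omega_L$ is not rational.
\end{itemize}
\end{theorem}

For affine vertex algebras the answer in higher rank turns out to be almost always negative.

\begin{theorem}\label{thmC}
Let $\g$ be simple of rank $\ell\ge2$, let $k<0$ be admissible, and let $\ft$ be a Cartan subalgebra. The vacuum algebras of $V_k(\g)$ are quasi-lisse and irrational, and
$$\dim X_{\Omega_L}=\dim X_{V_k(\g)}-2\ell .$$
The parafermion algebra $K(\g,k)$ has a $C_2$-cofinite simple current extension if and only if
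$$\g=\mathfrak{sl}(3),\ k\in\{-\tfrac32,-\tfrac12\},\qquad\text{or}\qquad \g=\mathfrak{sp}(2\ell),\ k=-\tfrac12 .$$
\end{theorem}

In rank one, which is the setting of \cite{ACR}, condition (a) always holds. The family which continues that case to higher rank consists of $W$-algebras.

\begin{theorem}\label{thmD}
Let $n\ge3$ and $k=-n+p/q$, where $p,q\ge n$ are coprime and $(n-1)p<nq$. The vacuum algebras of the simple subregular $W$-algebra $\mathcal W_k(\mathfrak{sl}(n),f_{\rm sub})$ are simple, $C_2$-cofinite and irrational.
\end{theorem}

The closest earlier result to Theorem \ref{thmA} is due to Arakawa, Ferrari and M\"oller \cite{AFM}. They treat $\beta\gamma$ systems coupled to free fermions, with a unimodular charge matrix, and prove the Higgs branch conjecture of \cite{BF} in that case. This extends work of Ferrari and Suter \cite{FeS}. Some nonabelian reductions of free fields are treated in \cite{ADS}. The construction in \cite{AFM} uses sheaves of vertex algebras on a symplectic resolution, which are not available for a general $W$.

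Our main tool is instead Theorem \ref{lift}. For a simple algebra $W$ graded by an abelian group, it identifies the points of $X_{W^0}$ which come from $X_W$. For finite groups, abelian or not, Riesen \cite{Ri} proved that the fixed point algebra is of finite type and that its variety is the quotient of $X_W$. For a torus there are additional points, which we detect by exponential factors in correlation functions. Several ideas in the proofs are borrowed. Comparing two groupings of four charged fields into neutral pairs goes back to Miyamoto's work on cyclic orbifolds \cite{Mi}. The minimization in Section \ref{slift} is modelled on the minimal $K$-types of Moy and Prasad \cite{MP}. Twisting by irregular connections appears in \cite{FL}, and cancelling the level by fermions or a lattice in \cite{CG}. The proof of irrationality uses localization as in \cite{Ma}.

\section{Associated varieties and Hamiltonian reduction}

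In this section we fix notation and prove the geometric lemma that we need.

\subsection{The $C_2$-algebra}
We write $\partial=L(-1)$, $W_+=\bigoplus_{\Delta>0}W_\Delta$, and
$$Y(a,z)=\sum_{n\in\Z}a_{(n)}z^{-n-1}=\sum_{n\in\Z}a[n]z^n .$$
The commutator formula becomes
\begin{equation}\label{comm}
\big[a[m],b[n]\big]=\sum_{j\ge0}\binom{-m-1}{j}(a_{(j)}b)[m+n+j+1].
\end{equation}
Let $C_2(W)$ be the span of all $a[n]b$ with $n\ge1$. Then $R_W=W/C_2(W)$ is a Poisson algebra with product $a[0]b$ and bracket $a_{(0)}b$, and $X_W$ is its maximal spectrum. Thus a point of $X_W$ is a linear functional $x$ on $W$ with
$$x(\vac)=1,\qquad x(a[n]b)=\delta_{n,0}\,x(a)x(b)\quad(n\ge0).$$
The vertex $o$ of the cone $X_W$ is the projection onto $W_0$. We use the following known facts.
\begin{itemize}
\item[(F1)] Homogeneous vectors strongly generate $W$ if and only if they generate $R_W$ \cite{Li3,Ar1}. So $W$ is $C_2$-cofinite if and only if it is of finite type and $X_W=\{o\}$.
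\item[(F2)] Consider monomials $a_1[n_1]\cdots a_m[n_m]\vac$, $n_i\ge0$, in homogeneous strong generators, and call $\sum\wt a_i$ the \emph{size}. Split the factors of a monomial into two groups, giving monomials $u$ and $v$. Then the monomial equals $u[0]v$ modulo monomials of smaller size \cite{Li2}.
\item[(F3)] The submodule generated by a vector $v$ of a weak module is spanned by the vectors $a_{(n)}v$ \cite[Section 4.5]{LL}. If $W$ is simple and $a,b\ne0$, then $Y(a,z)b\ne0$ \cite[Proposition 11.9]{DL}.
\item[(F4)] $W$ is spanned by the vectors $a_1[n_1]\cdots a_m[n_m]\vac$ with $n_1>\dots>n_m\ge0$, where the $a_i$ lie in any given graded complement of $C_2(W)$ \cite{GN,Li3}.
\end{itemize}

\subsection{Symplectic leaves of a reduction}
If an affine Poisson variety has finitely many leaves, then they are smooth locally closed subvarieties \cite{BG}. Conversely, if every irreducible closed Poisson subvariety is generically symplectic, there are finitely many leaves, by Noetherian induction.

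\begin{lemma}\label{leaves}
Let $X$ be an affine Poisson variety with finitely many leaves and a Hamiltonian action of a torus $A$. Let $X\ham A\to Y$ be a bijective Poisson morphism of affine varieties. Then $Y$ has finitely many leaves, and
$$\dim Y\le\max_{\mathcal L}\,(\dim\mathcal L-2r_{\mathcal L}).$$
Here $\mathcal L$ runs over the leaves of $X$, and $r_{\mathcal L}$ is the codimension in $A$ of the kernel of its action on $\mathcal L$.
\end{lemma}

\begin{proof}
Let $p:\mu^{-1}(0)\to Y$ be the natural map. Each fibre of $p$ contains exactly one closed orbit. Let $Y'\subset Y$ be an irreducible closed Poisson subvariety. Only finitely many subgroups of $A$ are stabilizers of points of $X$. Choose one of them, $S$, of maximal dimension such that $X^S\cap p^{-1}(Y')$ dominates $Y'$. Let $N$ be an irreducible component of this intersection which dominates $Y'$. Over a general point of $Y'$, all orbits in $X^S$ have dimension $\dim A-\dim S$, and hence are closed. So the general fibre of $N\to Y'$ is a single orbit.

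For $f\in\C[Y]$ choose $\tilde f\in\C[X]^A$ extending $f\circ p$. The derivation $\{\tilde f,\cdot\}$ kills the components of $\mu$ and commutes with $A$. A derivation preserving an ideal preserves its minimal primes. Hence the Hamiltonian vector field of $\tilde f$ is tangent to $\mu^{-1}(0)$, to $p^{-1}(Y')$, to $X^S$, and so to $N$.

Let $x$ be a general point of $N$. Near $x$, the variety $N$ is smooth and lies in one leaf $\mathcal L$, and $T_{p(x)}Y'=T_xN/\fa x$. Since $\mu$ vanishes on $N$, the symplectic form of $\mathcal L$ descends to this quotient. Every covector $df$ on the quotient is obtained by pairing with a vector, namely the Hamiltonian vector of $\tilde f$. So the descended form is nondegenerate, and its inverse is the Poisson bivector of $Y'$. This proves the first claim.

The space $T_xN$ lies in the orthogonal complement of $\fa x$ in the symplectic space $(T_x\mathcal L)^S$. Therefore
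$$\dim Y'\le\dim(T_x\mathcal L)^S-2(\dim A-\dim S).$$
A subgroup of $S$ acting trivially on $T_x\mathcal L$ acts trivially on $\mathcal L$. So the image of $S$ in ${\rm Sp}(T_x\mathcal L)$ has dimension at least $\dim S-\dim A+r_{\mathcal L}$. Its weights come in opposite pairs, so $(T_x\mathcal L)^S$ has codimension at least twice this number. The bound follows.
\end{proof}

\section{The associated variety of a neutral subalgebra}\label{sneutral}

In this section $W=\bigoplus_{\lambda\in\Gamma}W^\lambda$ is simple, of finite type, and graded by an abelian group $\Gamma$. The conformal vector lies in $U=W^0$. We call $\lambda$ the \emph{charge}, and homogeneous means homogeneous for both weight and charge. Fix homogeneous strong generators $v_1,\dots,v_r$, of weights $\Delta_i>0$ and charges $\lambda_i$.

By (F3), for each homogeneous $c\ne0$ there are a homogeneous $b$ and an integer $j$ with $b_{(j)}c=\vac$. Also by (F3), the charges which occur form a subgroup. We may assume it is $\Gamma$, which is then finitely generated. For each $\lambda$ fix homogeneous vectors $b_\lambda\in W^{-\lambda}$ and $c_\lambda\in W^\lambda$ such that $\vac$ is a coefficient of $Y(b_\lambda,w)c_\lambda$.

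\subsection{A differential equation for correlation functions}
Let $\kappa>0$ be an even integer which bounds the order of locality of any two of the vectors $a_1,\dots,a_m$. The series
$$\langle a_1,\dots,a_m\rangle(z)=\prod_{i<j}(z_i-z_j)^\kappa\,Y(a_1,z_1)\cdots Y(a_m,z_m)\vac$$
lies in $W[[z_1,\dots,z_m]]$ and is invariant under permutations of the pairs $(a_i,z_i)$. If $\kappa$ also works after adding $b$ and $c$ to the list, then
\begin{multline}\label{assoc}
\langle b,c,a_1,\dots,a_m\rangle(t+w_1,t+w_2,z)\\
=\prod_{i=1}^2\prod_{j=1}^m(t+w_i-z_j)^\kappa\;Y\big(\langle b,c\rangle(w),t\big)\langle a_1,\dots,a_m\rangle(z).
\end{multline}
This is associativity \cite[Chapter 3]{FHL}: paired with a vector of the graded dual, both sides give the numerator of the same rational function.

\begin{lemma}\label{ode}
Let $\chi:R_U\to\mathcal A$ be a homomorphism to a commutative algebra, and let $\varphi:W^\nu\to\mathcal A$ be a linear map with
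$$\varphi(u[n]v)=\delta_{n,0}\,\chi(u)\varphi(v)\qquad(u\in U,\ v\in W^\nu,\ n\ge0).$$
Let $a_1,\dots,a_m$ have charges $\alpha_1,\dots,\alpha_m$ with sum $\nu$. Choose $\kappa$ for all the vectors $a_j,b_{\alpha_j},c_{\alpha_j}$, and put
$$F(z)=\varphi\big(\langle a_1,\dots,a_m\rangle(z)\big),\qquad g_\alpha(w)=w^\kappa\chi\big(Y(b_\alpha,w)c_\alpha\big).$$
Then for every $i$
$$(\partial_{z_i}+\partial_w)^{2\kappa m+1}\big(F(z)\,g_{\alpha_i}(w)\big)=0.$$
\end{lemma}

\begin{proof}
Put $b=b_{\alpha_i}$, $c=c_{\alpha_i}$ and $P(w_1,w_2,z)=\varphi(\langle b,c,a_1,\dots,a_m\rangle)$. The coefficients of $\langle b,c\rangle$ lie in $U$. Since $\chi\circ\partial=0$, we have $\chi(\langle b,c\rangle)=g_{\alpha_i}(w_1-w_2)$. By \eqref{assoc} and the hypothesis on $\varphi$, the series $P(t+w_1,t+w_2,z)$ has degree at most $2\kappa m$ in $t$. Taking the coefficient of $t^{2\kappa m}$ gives
$$\frac{(\partial_{w_1}+\partial_{w_2})^{2\kappa m}}{(2\kappa m)!}P=g_{\alpha_i}(w_1-w_2)F(z).$$
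The pair $b,a_i$ is neutral as well. The same degree bound for this pair gives $(\partial_{w_1}+\partial_{z_i})^{2\kappa m+1}P=0$. The two operators commute, and the lemma follows on setting $w_2=0$.
\end{proof}

\subsection{Finiteness}
The next statement is needed only as a preliminary.

\begin{lemma}\label{finite}
\begin{itemize}
\item[(1)] For each $\nu$, the span of the vectors $u[n]v$ with $u\in U_+$, $v\in W^\nu$, $n\ge0$ has finite codimension in $W^\nu$.
\item[(2)] $U$ is of finite type.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\varphi\ne0$ be a functional on $W^\nu$ supported in a single weight $d>0$. For (1), assume that $\varphi$ kills the indicated span. For (2), assume that $\nu=0$ and that $\varphi$ kills $C_2(U)$ and all $u[0]v$ with $u,v\in U_+$. Weight spaces are finite-dimensional, so in view of (F1) it suffices in both cases to bound $d$.

Choose a monomial $a_1[n_1]\cdots a_m[n_m]\vac$ in the generators, of minimal size, on which $\varphi$ is nonzero. By (F2), no proper nonempty subfamily of $a_1,\dots,a_m$ has total charge zero. The multiplicity vectors in $\Z_{\ge0}^r$ of nonempty families with this property and of total charge $\nu$ are pairwise incomparable. By Dickson's lemma there are finitely many of them. So $m$ is bounded independently of $\varphi$.

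Fix one $\kappa$ for all $v_i,b_{\lambda_i},c_{\lambda_i}$. Then $F=\varphi(\langle a_1,\dots,a_m\rangle)$ is a nonzero homogeneous polynomial of degree $d-\sum\wt a_i+\kappa\binom m2$. It remains to bound its degree in each variable.

For (1), apply Lemma \ref{ode} with $\chi=o$. Here $g_{\alpha_i}=w^e$ for some $e\ge0$. The lemma says that $F(z_1,\dots,z_i+t,\dots,z_m)(w+t)^e$ has degree at most $2\kappa m$ in $t$. So $\deg_{z_i}F\le2\kappa m$.

For (2), the map $o+\epsilon\varphi$ is a homomorphism $R_U\to\C[\epsilon]/(\epsilon^2)$. Use it for both maps in Lemma \ref{ode}. The coefficient of $\epsilon$ gives
$$(\partial_{z_i}+\partial_w)^{2\kappa m+1}\big(F(z)w^e+F_0(z)g_1(w)\big)=0,$$
where $g_1$ is a polynomial and $F_0=o(\langle a_1,\dots,a_m\rangle)$ has degree less than $\kappa m^2$. Applying $\partial_{z_i}^{\kappa m^2}$ removes the second term. Hence $\deg_{z_i}F\le\kappa m^2+2\kappa m$.
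\end{proof}

\subsection{The exponent of a point}
Let $x\in X_U$. For $a\in W^\lambda$ and $b\in W^{-\lambda}$ put
$$f_{a,b}(z)=x\big(Y(a,z)b\big)\in\C((z)).$$

\begin{proposition}\label{exponent}
There is a unique homomorphism $\xi_x:\Gamma\to\C$ such that
$$f_{a,b}(z)\in e^{\xi_x(\lambda)z}\,z^{d_\lambda}\,\C[z^{-1}]\qquad(a\in W^\lambda,\ b\in W^{-\lambda}),$$
with integers $d_\lambda$ independent of $a$ and $b$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{ode} with $\varphi=\chi=x$, and suppose that $F\ne0$. Note that $g_{\alpha_i}\ne0$, because $x(\vac)=1$. Let $I\subset\C[\partial_{z_i}]$ and $J\subset\C[\partial_w]$ be the annihilators of $F$ and $g_{\alpha_i}$. The lemma says that $\partial_{z_i}+\partial_w$ is nilpotent in $\C[\partial_{z_i}]/I\otimes\C[\partial_w]/J$. So any zero of $I$ and any zero of $J$ have sum zero. Both zero sets are nonempty, so they are $\{\xi\}$ and $\{-\xi\}$ for some $\xi\in\C$.

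Thus $g_{\alpha_i}\in e^{-\xi w}\C[w]$. Changing $\kappa$ multiplies $g_{\alpha_i}$ by a power of $w$, so $\xi=\xi_x(\alpha_i)$ depends only on $x$ and $\alpha_i$. Doing this for every $i$ gives
\begin{equation}\label{expF}
F\in\exp\Big(\sum_i\xi_x(\alpha_i)z_i\Big)\,\C[z_1,\dots,z_m].
\end{equation}
Since $x\circ\partial=0$, we have $\sum_i\partial_{z_i}F=0$, and so $\sum_i\xi_x(\alpha_i)=0$.

Whenever $\alpha_1+\alpha_2+\alpha_3=0$, (F3) provides $a_i\in W^{\alpha_i}$ such that $\vac$ is a coefficient of $Y(a_1,z_1)Y(a_2,z_2)a_3$. For these vectors $F\ne0$. Hence $\xi_x$ is defined on all of $\Gamma$ and is additive. The case $m=2$ of \eqref{expF} gives $f_{a,b}\in e^{\xi_x(\lambda)z}\C[z^{\pm1}]$.

To bound the degrees, use $f_{a,b}(z)=f_{b,a}(-z)$, which follows from skew-symmetry, and
$$f_{a,u[n]b}=\delta_{n,0}\,x(u)f_{a,b}-\sum_{j\ge0}\binom{-n-1}{j}z^{-n-j-1}f_{u_{(j)}a,b}\qquad(u\in U_+,\ n\ge0).$$
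The pairs on the right have smaller total weight than the pair on the left. By Lemma \ref{finite}(1) and induction on the total weight, all $f_{a,b}$ with given $\lambda$ lie in the $\C[z^{-1}]$-span of finitely many of them.
\end{proof}

We call $\xi_x$ the \emph{exponent} of $x$.

\begin{theorem}\label{lift}
A point $x\in X_U$ is the restriction of a point of $X_W$ if and only if $\xi_x=0$.
\end{theorem}

\subsection{Proof of Theorem \ref{lift}}\label{slift}
If $x$ is a restriction, then every $f_{a,b}$ lies in $\C[z^{-1}]$, and so $\xi_x=0$. Assume conversely that $\xi_x=0$. Extend $x$ to $W$ by zero on the $W^\lambda$ with $\lambda\ne0$. Modes act on the full dual $W^*$ from the right, by composition.

\smallskip
\emph{Step 1. A space of functionals.}
Let $M$ be the space of all $\psi\in W^*$ with the following properties.
\begin{itemize}
\item[(i)] For each $\lambda$ there is $d$ such that $\psi\,a[n]=0$ for all $a\in W^\lambda$ and $n>d$.
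\item[(ii)] For $u\in U$ and $n\ge0$, some power of $D=u[n]-\delta_{n,0}x(u)$ kills $\psi$.
\end{itemize}
Then $x\in M$ by Proposition \ref{exponent}. We claim that $M$ is stable under each mode $a[m]$, $a\in W^\lambda$. Property (i) is preserved, by \eqref{comm}. For (ii), write
$$\psi\,a[m]\,D^k=\sum_{i=0}^k\binom ki\,\psi D^{k-i}\,[\dots[a[m],D],\dots,D],$$
with $i$ brackets in the $i$-th term. By \eqref{comm}, this iterated bracket is a combination of modes $a'[m']$ with $a'\in W^\lambda$ and $m'\ge m+i$. Only finitely many $\psi D^j$ are nonzero, and each satisfies (i). So all terms vanish for large $k$.

\smallskip
\emph{Step 2. Leading terms.}
Let $s\ge0$ and $\theta\in\Hom(\Gamma,\R)$. For $a\in W^\lambda_\Delta$ define
$$\deg a[n]=n-s\Delta-\theta(\lambda).$$
The degree of a product $a_1[n_1]\cdots a_m[n_m]$ is the sum of the degrees, and its size is $\sum\wt a_i$. In \eqref{comm}, the $j$-th term has size smaller by $j+1$, and degree larger by $(j+1)(s+1)$, than $a[m]b[n]$.

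Let $M(s,\theta)$ be the space of those $\psi\in M$ which are killed by all $v_i[n]$ of positive degree. We claim that such a $\psi$ is killed by every product of modes of positive degree.

We use induction on the size. A product of modes of generators which has positive degree contains a factor of positive degree. Moved to the left, this factor kills $\psi$, and the commutators are covered by induction. For a general product, write each vector as a combination of normally ordered products of derivatives of generators. Recall that $(\partial a)[n]=(n+1)a[n+1]$. Each mode then becomes a sum, finite on any given vector, of products of modes of generators whose size is no larger and whose degree is no smaller. This proves the claim.

For $a\in W^\lambda_\Delta$ let $\sigma(a)=a[s\Delta+\theta(\lambda)]$ if this index is an integer, and $\sigma(a)=0$ otherwise. By the claim, $\sigma(a)$ preserves $M(s,\theta)$ and $\sigma(\partial a)$ acts on it by zero. If $a[m]b[n]$ has degree zero, the claim also gives $\psi\,a[m]b[n]=\psi\,b[n]a[m]$. This vanishes unless both factors have degree zero. Hence on $M(s,\theta)$ we have
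$$\sigma(a[0]b)=\sigma(a)\sigma(b)=\sigma(b)\sigma(a).$$
So $\sigma$ makes $M(s,\theta)$ into an $R_W$-module.

\smallskip
\emph{Step 3. The least value of $s$.}
For large $s$ we have $x\in M(s,0)$. From now on let $s$ be the infimum of all $s'\ge0$ such that $M(s',\theta')\ne0$ for some $\theta'$. We show that it is attained. Take $s_k\to s$ with $M(s_k,\theta_k)\ne0$. After passing to a subsequence, write $\theta_k=\theta'_k+\nu_k$ with $\nu_k\in\Hom(\Gamma,\Z)$ and $\theta_k'\to\theta'$. For large $k$ and all $i$,
$$\lfloor s_k\Delta_i+\theta'_k(\lambda_i)\rfloor\le\lfloor s\Delta_i+\theta'(\lambda_i)\rfloor .$$
Hence $M(s_k,\theta_k)\subset M(s,\theta'+\nu_k)$.

Fix $\theta$ with $M(s,\theta)\ne0$. Since $R_W$ is Noetherian, some nonzero $\psi\in M(s,\theta)$ has a prime annihilator $\mathfrak p\subset R_W$.

\smallskip
\emph{Step 4. The least value is zero.}
Suppose that $s>0$. For homogeneous $u\in U_+$, the operator $\sigma(u)$ is zero or is $u[n]$ with $n>0$. By (ii), $u\in\mathfrak p$. Let $I=\{i:v_i\notin\mathfrak p\}$. Since $\mathfrak p$ is prime, no nonempty monomial in the $v_i$, $i\in I$, has charge zero. So no nontrivial nonnegative combination of the $\lambda_i$, $i\in I$, vanishes in $\Gamma\otimes\R$. By Gordan's theorem there is $\eta\in\Hom(\Gamma,\R)$ with $\eta(\lambda_i)>\Delta_i$ for all $i\in I$.

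Replace $(s,\theta)$ by $(s-\epsilon,\theta+\epsilon\eta)$, with $\epsilon>0$ small. For $i\in I$, the degrees of the modes $v_i[n]$ decrease. For $i\notin I$, a mode $v_i[n]$ of positive new degree had old degree $\ge0$. It kills $\psi$, because $\psi\,\sigma(v_i)=0$. So $\psi\in M(s-\epsilon,\theta+\epsilon\eta)$, contrary to the choice of $s$.

Therefore $s=0$, and $\sigma(u)=u[0]$ for $u\in U$. By (ii), $u-x(u)\vac\in\mathfrak p$. Any maximal ideal containing $\mathfrak p$ is a point of $X_W$ which restricts to $x$. \qed

\subsection{Points on conical leaves}

\begin{corollary}\label{euler}
Let $Y\subset X_U$ be a closed conical Poisson subvariety with finitely many leaves. Then every point of $Y$ is the restriction of a point of $X_W$. In particular, if $W$ is $C_2$-cofinite, then $Y\subset\{o\}$.
\end{corollary}

\begin{proof}
Dilations rescale the bracket. They permute the finitely many leaves of $Y$, and so preserve each of them. Hence at any $x\in Y$ the Euler vector field is a Hamiltonian vector. That is, there is $u\in U$ with $x(L(0)v)=x(u_{(0)}v)$ for all $v\in U$. Applying this to the coefficients of $Y(a,z)b$, for homogeneous $a\in W^\lambda$ and $b\in W^{-\lambda}$, we get
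$$\Big(z\frac{d}{dz}+\wt a+\wt b\Big)f_{a,b}=f_{u_{(0)}a,b}+f_{a,u_{(0)}b}.$$
By Proposition \ref{exponent} we can choose $a,b$ so that $e^{-\xi_x(\lambda)z}f_{a,b}$ has the largest possible degree $d$. Comparing the coefficients of $z^{d+1}e^{\xi_x(\lambda)z}$ gives $\xi_x(\lambda)=0$. Now apply Theorem \ref{lift}.
\end{proof}

\section{BRST reduction by a torus}\label{sbrst}

In this section we prove Theorem \ref{thmA}. Choose an isotropic subspace $\fa'$ dual to $\fa$ in the given Heisenberg subspace, and put $\h=\fa\oplus\fa'$. Grade $W$ by the weights of $\fa$, so that $U=W^A$ and $\Hom(\Gamma,\C)=\fa$. Let $J=\sum_{n\ge1}\fa(-n)Z$. This is an ideal of $Z$, because $\fa$ is central in $Z$.

\subsection{The vertex operator algebra $H$}
Let $\Omega(U)$ be the space of vectors of $U$ killed by all $\h(n)$ with $n>0$. Write $\fa_-$ and $\fa'_-$ for the spans of the negative modes. By \cite[Theorem 1.7.3]{FLM},
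\begin{equation}\label{fock}
U=S(\fa'_-)\otimes Z,\qquad Z=S(\fa_-)\otimes\Omega(U).
\end{equation}
Thus $H=Z/J\cong\Omega(U)$ as a vector space.

Let $\omega_\h=\sum h_i(-1)h'_i(-1)\vac$, with dual bases $h_i$ of $\fa$ and $h_i'$ of $\fa'$. Then $\omega-\omega_\h$ is a Virasoro vector commuting with $\h$. The operators $(\omega_\h)_{(0)}$ and $(\omega_\h)_{(1)}$ map $Z$ into $J$. So $\omega-\omega_\h$ is a conformal vector of $H$, and it gives the grading inherited from $W$.

A proper ideal of $H$ is graded, hence contained in $H_+$. It therefore lies in the image of
$$N=\{v\in\Omega(U):\ o(Y(u,z)v)=0\ \text{for all }u\in\Omega(U)\}.$$
The space $N$ is stable under $\h(0)$. For $h\in\h$, $m\ge1$, $u\in U$ and $v\in\Omega(U)$ we have
$$o\big(Y(h(-m)u,z)v\big)=(-1)^{m-1}z^{-m}\,o\big(Y(u,z)h(0)v\big).$$
So for $v\in N$ we get $o(Y(u,z)v)=0$ for all $u\in U$ by \eqref{fock}, and then for all $u\in W$ by charge. By (F3), $N=0$. Hence $H$ is simple.

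\subsection{The $C_2$-algebra of $H$}

\begin{lemma}\label{RZ}
The inclusion $Z\subset U$ induces an isomorphism of algebras $R_Z\cong R_U/\fa'R_U$.
\end{lemma}

\begin{proof}
Put $I=\fa'_-U$. Then $U=Z\oplus I$, and the image of $I$ in $R_U$ is $\fa'R_U$. So it suffices to show that $u_{(k)}v\in C_2(Z)+I$ for $u,v\in U$ and $k\le-2$. We use induction on $\wt u+\wt v$. The statement is clear if $u,v\in Z$. Let $h\in\fa'$ and $m\ge1$.

If $u=h(-m)u'$, the iterate formula expresses $u_{(k)}v$ modulo $I$ through the vectors $u'_{(k-m-j)}h(j)v$, $j\ge0$. If $v=h(-m)v'$, the commutator formula expresses it modulo $I$ through the vectors $(h(j)u)_{(k-m-j)}v'$, $j\ge0$. The induction hypothesis applies in both cases.
\end{proof}

By Lemmas \ref{finite} and \ref{RZ}, the algebras $R_Z$ and $R_H=R_Z/\fa R_Z$ are finitely generated. So $H$ is of finite type.

\subsection{Proof of Theorem \ref{thmA}}
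The Poisson homomorphism $R_Z\to R_W^A$ defines a morphism
$$\rho:X_W\git A\longrightarrow X_Z .$$
We show that $\rho$ is bijective. For $\eta\in\fa$ put $\tau_\eta=e^{\eta(1)}$. The commutator formula gives
$$\tau_\eta\,Y(a,z)b=e^{\lambda(\eta)z}\,Y(\tau_\eta a,z)\,\tau_\eta b\qquad(a\in W^\lambda).$$
So $\tau_\eta$ is an automorphism of the vertex algebra $U$, and for $x\in X_U$
\begin{equation}\label{shift}
\xi_{x\circ\tau_\eta}=\xi_x+\eta .
\end{equation}
It fixes $Z$ pointwise and sends $h\in\fa'$ to $h+(\eta,h)\vac$.

By Lemma \ref{RZ}, each point of $X_Z$ extends to a unique $x\in X_U$ vanishing on $\fa'$. The point $x\circ\tau_{-\xi_x}$ has the same restriction to $Z$ and has exponent zero. By Theorem \ref{lift} it comes from $X_W$. So $\rho$ is surjective.

Let $y,y'\in X_W$ agree on $Z$. Choose $\eta,\eta'\in\fa$ so that $y|_U\circ\tau_\eta$ and $y'|_U\circ\tau_{\eta'}$ vanish on $\fa'$. These two points coincide, by Lemma \ref{RZ}. Their exponents are $\eta$ and $\eta'$, by \eqref{shift}. So $\eta=\eta'$ and $y|_U=y'|_U$. Since $U$ maps onto $R_W^A$, the points $y$ and $y'$ have the same image in $X_W\git A$. So $\rho$ is injective.

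The map $\rho$ is a morphism of cones, and only the vertex maps to the vertex. By the graded Nakayama lemma it is finite. Restricting $\rho$ to the common zeros of $\fa$ gives the finite bijective Poisson morphism $X_W\ham A\to X_H$. The last assertion of the theorem follows from Lemma \ref{leaves}. \qed

\begin{remark}
The morphism need not be an isomorphism. Let $W$ be one $\beta\gamma$ system tensored with a Heisenberg algebra which cancels its level. Then $X_W\ham A$ is a line with a coordinate of weight one. But $H$ is the singlet algebra of central charge $-2$, which has no vectors of weight one.
\end{remark}

\section{The vacuum algebra and extensions of the parafermion algebra}

In this section we prove Theorem \ref{thmB}. We have $V=\bigoplus_{\lambda\in Q}V^\lambda$ with $V^\lambda=K_\lambda\otimes M(1,\lambda)$, where $M(1,\lambda)$ is a Fock module. We identify $\ft$ with $\ft^*$ by the form.

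\subsection{A realization of $\Omega_L$}\label{sreal}
Let $L^+$ be the group $L$ with the opposite form. It is even and positive definite, so $V_{L^+}$ is simple and $C_2$-cofinite \cite{DLM}. Hence
$$W=V\otimes V_{L^+}$$
is simple and of finite type, and $X_W=X_V$. For $h\in\ft$ let $h^+$ be the Heisenberg current of $V_{L^+}$ with $h^+(0)e^\lambda=\lambda(h)e^\lambda$. Then $(h_1^+,h_2^+)=-(h_1,h_2)$. So
$$\fa=\{h-h^+:h\in\ft\},\qquad\fa'=\{h+h^+:h\in\ft\}$$
are dual isotropic subspaces, and $\fa$ is integral with torus $T$. In the notation of Section \ref{sbrst},
$$\Omega(U)=\bigoplus_{\lambda\in L}K_\lambda\otimes e^\lambda .$$
For $u\in K_\lambda$, the field $Y(u\otimes e^\lambda,z)$ is a product of three factors. They are the $Z$-operator of $u$ in the sense of Lepowsky and Wilson, the operator $e^\lambda$ of the twisted group algebra of $L$, and exponentials in the modes of $\lambda-\lambda^+\in\fa$. The last factor acts trivially on $Z/J$. Thus $H(W,\fa)$ is $\Omega_L$ with the vertex algebra structure of \cite{DL,Li1}. Its conformal vector is that of $K$.

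By Theorem \ref{thmA}, $\Omega_L$ is simple and of finite type, it is quasi-lisse if $V$ is, and $X_V\ham T\to X_{\Omega_L}$ is bijective. The functions $h^+$ vanish on $X_W$, so $\fa'$ vanishes on $\mu^{-1}(0)$. Since $R_U\to R_W^T$ is onto, Lemma \ref{RZ} shows that $R_Z\to\C[X_V\ham T]$ is onto. So the bijection is a closed embedding, hence an isomorphism of reduced varieties. This proves (1).

\subsection{Simple current extensions}
Let $V$ be quasi-lisse. The implication (a)$\Rightarrow$(b) follows from (1) and (F1), and (b)$\Rightarrow$(c) is clear.

Assume (c), and let $B$ be a $C_2$-cofinite simple current extension of $K$. Since $V^0=K\otimes M(1,0)$, the algebra $R_V^T$ is generated by $\ft$ and the image of $K$. So $X_V\ham T$ is a closed conical Poisson subvariety of $X_K$. It has finitely many leaves by Lemma \ref{leaves}. Corollary \ref{euler}, applied to the graded algebra $B$ with $B^0=K$, shows that it is a point. This proves (2).

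\begin{remark}
The proof of {\rm(c)}$\Rightarrow${\rm(a)} does not use the sign of the level, but it does need $V$ to be quasi-lisse. By \cite{AM2}, $K(\mathfrak{sl}(n),-1)$ is a tensor power of the singlet algebra, so it extends to a tensor power of the triplet algebra. On the other hand, for $n\ge4$ the variety of $V_{-1}(\mathfrak{sl}(n))$ consists of the traceless parts of matrices of rank at most one \cite{AMo}. The matrix with all entries $1$ gives a point of $X_V\ham T$ different from the vertex.
\end{remark}

\subsection{Irrationality}
Assume that $T$ acts nontrivially on $X_V$. We construct an $\Omega_L$-module, graded by conformal weights bounded below, in which $\Omega_L$ is a submodule without a complement. This will prove (3).

Choose homogeneous strong generators $v_i$ of $V$, of weights $\Delta_i>0$ and charges $\lambda_i$. Some $v_i$ of nonzero charge is not nilpotent in $R_V$. So we can choose $\theta\in\Hom(Q,\R)$ such that $\theta(\lambda_i)\le\Delta_i$ for all non-nilpotent $v_i$, with equality for at least one of them. For $v\in V^\lambda_\Delta$ put $\delta(v)=\Delta-\theta(\lambda)$. Taking a normally ordered power of a generator with equality, we obtain a homogeneous $a\in V_+$ which is not nilpotent in $R_V$, has $\delta(a)=0$, and has charge $\alpha\in L$.

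Only finitely many monomials in the nilpotent generators are nonzero in $R_V$. So $\delta\ge-C$ on $R_V$ for some constant $C$. A vector as in (F4) then has $\delta\ge\binom m2-mC$. Hence $\delta$ is bounded below on $V$.

Put $f=a[0]$. We have $\delta(a_{(j)}b)=\delta(b)-j-1$. By \eqref{comm}, it follows that for each $b\in V$ some power of $\ad f$ kills $Y(b,z)$. In particular, the vectors killed by a power of $f$ form a submodule of $V$. It does not contain $\vac$, so $f$ is injective.

Let $V'=\C[f^{\pm1}]\otimes_{\C[f]}V\supset V$. This is the Ore localization of $V$ at the locally ad-nilpotent element $f$ of the algebra generated by the modes. The modes act on it by
$$Y(b,z)f^nv=\sum_{j\ge0}(-1)^j\binom nj f^{n-j}\big((\ad f)^jY(b,z)\big)v\qquad(n\in\Z,\ v\in V).$$
These series are truncated below, uniformly in $n$. Any component of the Jacobi identity, applied to $f^nv$, takes the form $f^{n-n_0}P(n)=0$, where $P$ is a polynomial with values in $V$ and $n_0$ is independent of $n$. It holds for large $n$, so $P=0$. Thus $V'$ is a weak $V$-module.

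The module $V'$ is graded by weight and charge, and $\delta$ is bounded below on it. So $V'^{\lambda}=K'_\lambda\otimes M(1,\lambda)$ for $K$-modules $K'_\lambda\supset K_\lambda$. Applying the construction \eqref{defH} to the $W$-module $V'\otimes V_{L^+}$ gives an $\Omega_L$-module
$$\Omega'_L=\bigoplus_{\lambda\in L}K'_\lambda\supset\Omega_L .$$
The conformal weights of $K'_\lambda$ are at least $\theta(\lambda)-\frac12(\lambda,\lambda)$ minus a constant. Since the form is negative definite, the weights of $\Omega'_L$ are bounded below.

Suppose that $\Omega_L$ is a direct summand of $\Omega'_L$. Then $K_{-\alpha}$ is a summand of the $K$-module $K'_{-\alpha}$. So $V'^{-\alpha}=V^{-\alpha}\oplus N$ for a $V^0$-submodule $N$. Since $f$ raises the weight, $f^{-1}\vac\notin V$, and therefore $N\ne0$. Choose $v\in N$ with $v\equiv f^{-1}\vac$ modulo $V$. Then $fv$ is a nonzero vector of $V^0$. By (F3), $b_{(n)}fv$ is a nonzero vector of $V^{-\alpha}$ for some $b\in V^{-\alpha}$ and some $n$. By (F3) again and by charge, this vector is a combination of vectors $c_{(k)}v$ with $c\in V^0$. So it lies in $N$, a contradiction. \qed

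\section{Affine vertex algebras and $W$-algebras}

\subsection{Proof of Theorem \ref{thmC}}
Let $h$, $h^\vee$ and $r^\vee$ be the Coxeter, dual Coxeter and lacing numbers of $\g$. An admissible level has the form $k=-h^\vee+p/q$ with $p,q$ coprime and positive, where $p\ge h^\vee$ if $(q,r^\vee)=1$ and $p\ge h$ otherwise. Arakawa \cite{Ar2} proved that $X=X_{V_k(\g)}$ is the closure of a nilpotent orbit, namely
\begin{equation}\label{arakawa}
X=\begin{cases}\{x\in\g:(\ad x)^{2q}=0\},&(q,r^\vee)=1,\\
\{x\in\g:\pi(x)^{2q/r^\vee}=0\},&\text{otherwise}.\end{cases}
\end{equation}
Here $\pi$ is the irreducible representation whose highest weight is the highest short root. If $k<0$, then $q\ge2$ and $X\ne\{0\}$. The form on the root lattice is $1/k$ times the normalized one, so $\ft$ has negative level. The torus $T$ acts faithfully on every nonzero orbit. By Theorem \ref{thmB}, $\Omega_L$ is quasi-lisse and irrational, with associated variety $X\ham T$.

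The minimal orbit has dimension $2h^\vee-2\ge2\ell$. So Lemma \ref{leaves} gives $\dim X\ham T\le\dim X-2\ell$. The variety $X$ is irreducible and spans $\g$. Hence a general point of $X$ has a nonzero component in every root space, and its $T$-orbit is closed of dimension $\ell$. So $X\git T$ is irreducible of dimension $\dim X-\ell$. The subvariety $X\ham T$ is nonempty and is cut out by $\ell$ equations. This proves the dimension formula.

Consequently $X\ham T$ is a point exactly when $X$ is the minimal orbit closure and $h^\vee=\ell+1$. The second condition means that $\g$ has type $A$ or $C$.

For $\g=\mathfrak{sl}(n)$, $n\ge3$, formula \eqref{arakawa} gives $X=\{x:x^q=0\}$. This is the minimal orbit closure only for $n=3$ and $q=2$. The negative levels of this kind have $p=3,5$, so $k=-\frac32,-\frac12$.

For $\g=\mathfrak{sp}(2\ell)$, let $x$ have Jordan type $(2,2,1^{2\ell-4})$. It lies in the closure of every nonzero orbit except the minimal one. We have $(\ad x)^3=0$, $\pi(x)^3=0$ and $\pi(x)^2\ne0$. So $X$ is the minimal orbit closure exactly when $q=2$. Then $p\ge2\ell+1$, and the only negative level is $k=-\frac12$. Theorem \ref{thmB}(2) completes the proof. \qed

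\smallskip
A quasi-lisse $\Z_{\ge0}$-graded vertex operator algebra has finitely many irreducible ordinary modules, and its character satisfies a modular linear differential equation \cite{AK}. This gives the following.

\begin{corollary}
Let $k<0$ be admissible for $\g$. Then $\Omega_L$ has finitely many irreducible ordinary modules, and $\sum_{\lambda\in L}{\rm ch}[K_\lambda](\tau)$ satisfies a modular linear differential equation.
\end{corollary}

Properties of this kind were the evidence for $C_2$-cofiniteness in \cite{CKLR,ACR}. They persist in every rank, although $C_2$-cofiniteness does not.

\subsection{Explicit example: $\g=\mathfrak{sl}(3)$}
Let $q\ge3$, so that $X$ is the nilpotent cone. The $T$-invariant functions on matrices with zero diagonal are generated by
$$u_1=x_{23}x_{32},\qquad u_2=x_{13}x_{31},\qquad u_3=x_{12}x_{21},$$
$$y_+=x_{12}x_{23}x_{31},\qquad y_-=x_{13}x_{32}x_{21},$$
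with the relation $y_+y_-=u_1u_2u_3$. Such a matrix is nilpotent when $u_1+u_2+u_3=0$ and $y_++y_-=0$. Therefore
$$X_{\Omega_L}\cong\{y^2=u_1u_2(u_1+u_2)\},$$
the Kleinian singularity of type $D_4$. For $q=2$ we obtain instead $C_2$-cofinite irrational algebras, of central charge $-10$ at $k=-\frac32$ and $-\frac{18}5$ at $k=-\frac12$.

\subsection{Proof of Theorem \ref{thmD}}
For $p,q\ge n$ the variety of $V_k(\mathfrak{sl}(n))$ is the nilpotent cone. Its subregular Drinfeld--Sokolov reduction is simple, since $k$ is admissible and $f_{\rm sub}$ has a good even grading \cite{AE}. So this reduction is $V=\mathcal W_k(\mathfrak{sl}(n),f_{\rm sub})$. By \cite{Ar2}, $X_V$ is the intersection of the nilpotent cone with the Slodowy slice. This is the Kleinian singularity of type $A_{n-1}$, which has two leaves.

We use the conformal vector of the Dynkin grading. Then $V$ is of CFT type, with a primary current $J$ and generators $G^\pm$ of weight $n/2$ and charge $\pm1$. By \cite{FS},
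$$(J,J)=\frac{(n-1)(k+n)}{n}-1=\frac{(n-1)p-nq}{nq}<0 .$$
Up to rescaling the coordinates, $X_V$ is the surface $G^+G^-=J^n$, and $\mu=J$. So $T$ acts nontrivially, and $X_V\ham T=\{G^+G^-=0\}\git T$ is a point. Now apply Theorem \ref{thmB}. \qed

\begin{remark}
These algebras are $\Z$-graded if $L\subset2Q$. The case $(p,q)=(n,n+1)$ is the one related to the triplet algebra $\mathcal W(n+1)$ in \cite{CRW}.
\end{remark}

\section{On other extensions of $K(\g,k)$}

The obstruction in Corollary \ref{euler} applies to extensions of CFT type which are graded by an abelian group. It says nothing about other conformal extensions. We expect the following stronger statement, which we have not proved.

\begin{conjecture}
Let $k$ be admissible, and assume that $\dim X_{V_k(\g)}>2\,{\rm rank}\,\g$. Then $K(\g,k)$ is not a conformal subalgebra of any simple $C_2$-cofinite vertex operator algebra.
\end{conjecture}

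\begin{thebibliography}{CKLR}

\bibitem[Ab]{Ab} T. Abe, A $\Z_2$-orbifold model of the symplectic fermionic vertex operator superalgebra, Math. Z. 255 (2007).

\bibitem[AM1]{AM1} D. Adamovi\'c, A. Milas, On the triplet vertex algebra $\mathcal W(p)$, Adv. Math. 217 (2008).

\bibitem[AM2]{AM2} D. Adamovi\'c, A. Milas, On some vertex algebras related to $V_{-1}(\mathfrak{sl}(n))$ and their characters, Transform. Groups 26 (2021).

\bibitem[AMW]{AMW} D. Adamovi\'c, A. Milas, Q. Wang, On parafermion vertex algebras of $\mathfrak{sl}(2)$ and $\mathfrak{sl}(3)$ at level $-\frac32$, Commun. Contemp. Math. 24 (2022).

\bibitem[AV]{AV} D. Adamovi\'c, I. Vukorepa, A $C_2$-cofinite non-rational principal $W$-algebra of type $D_4$, arXiv:2611.28661.

\bibitem[Ar1]{Ar1} T. Arakawa, A remark on the $C_2$-cofiniteness condition on vertex algebras, Math. Z. 270 (2012).

\bibitem[Ar2]{Ar2} T. Arakawa, Associated varieties of modules over Kac--Moody algebras and $C_2$-cofiniteness of $W$-algebras, Int. Math. Res. Not. (2015); arXiv:1004.1554.

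\bibitem[ADS]{ADS} T. Arakawa, X. Dai, B. Song, Faithful localization of vertex algebra modules, arXiv:2610.34953.

\bibitem[AE]{AE} T. Arakawa, J. van Ekeren, Rationality and fusion rules of exceptional $W$-algebras, J. Eur. Math. Soc. 25 (2023).

\bibitem[AFM]{AFM} T. Arakawa, A. E. V. Ferrari, S. M\"oller, Vertex superalgebras for hypertoric varieties and 3d abelian gauge theories, arXiv:2606.24708.

\bibitem[AK]{AK} T. Arakawa, K. Kawasetsu, Quasi-lisse vertex algebras and modular linear differential equations, arXiv:1610.05865.

\bibitem[AMo]{AMo} T. Arakawa, A. Moreau, Sheets and associated varieties of affine vertex algebras, Adv. Math. 320 (2017).

\bibitem[ACR]{ACR} J. Auger, T. Creutzig, D. Ridout, Modularity of logarithmic parafermion vertex algebras, Lett. Math. Phys. 108 (2018); arXiv:1704.05168.

\bibitem[BF]{BF} C. Beem, A. E. V. Ferrari, Free field realisation of boundary vertex algebras for abelian gauge theories in three dimensions, arXiv:2304.11055.

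\bibitem[BG]{BG} K. Brown, I. Gordon, Poisson orders, symplectic reflection algebras and representation theory, J. Reine Angew. Math. 559 (2003).

\bibitem[CG]{CG} K. Costello, D. Gaiotto, Vertex operator algebras and 3d $\mathcal N=4$ gauge theories, J. High Energy Phys. (2019).

\bibitem[CKLR]{CKLR} T. Creutzig, S. Kanade, A. Linshaw, D. Ridout, Schur--Weyl duality for Heisenberg cosets, Transform. Groups 24 (2019); arXiv:1611.00305.

\bibitem[CRW]{CRW} T. Creutzig, D. Ridout, S. Wood, Coset constructions of logarithmic $(1,p)$ models, Lett. Math. Phys. 104 (2014).

\bibitem[DL]{DL} C. Dong, J. Lepowsky, \emph{Generalized vertex algebras and relative vertex operators}, Birkh\"auser, 1993.

\bibitem[DLM]{DLM} C. Dong, H. Li, G. Mason, Modular-invariance of trace functions in orbifold theory and generalized Moonshine, Comm. Math. Phys. 214 (2000).

\bibitem[FL]{FL} B. Feigin, S. Lentner, Twisted vertex algebra modules for irregular connections: a case study, arXiv:2411.16272.

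\bibitem[FS]{FS} B. Feigin, A. Semikhatov, $\mathcal W_n^{(2)}$ algebras, Nuclear Phys. B 698 (2004).

\bibitem[FeS]{FeS} A. E. V. Ferrari, A. Suter, $L_1(\mathfrak{psl}_{n|n})$ from BRST reductions, associated varieties and nilpotent orbits, arXiv:2409.13028.

\bibitem[FHL]{FHL} I. Frenkel, Y.-Z. Huang, J. Lepowsky, On axiomatic approaches to vertex operator algebras and modules, Mem. Amer. Math. Soc. 104 (1993).

\bibitem[FLM]{FLM} I. Frenkel, J. Lepowsky, A. Meurman, \emph{Vertex operator algebras and the Monster}, Academic Press, 1988.

\bibitem[GN]{GN} M. Gaberdiel, A. Neitzke, Rationality, quasirationality and finite $W$-algebras, Comm. Math. Phys. 238 (2003).

\bibitem[LL]{LL} J. Lepowsky, H. Li, \emph{Introduction to vertex operator algebras and their representations}, Birkh\"auser, 2004.

\bibitem[Li1]{Li1} H. Li, On abelian coset generalized vertex algebras, Commun. Contemp. Math. 3 (2001).

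\bibitem[Li2]{Li2} H. Li, Vertex algebras and vertex Poisson algebras, Commun. Contemp. Math. 6 (2004).

\bibitem[Li3]{Li3} H. Li, Abelianizing vertex algebras, Comm. Math. Phys. 259 (2005).

\bibitem[Ma]{Ma} O. Mathieu, Classification of irreducible weight modules, Ann. Inst. Fourier 50 (2000).

\bibitem[Mi]{Mi} M. Miyamoto, $C_2$-cofiniteness of cyclic-orbifold models, Comm. Math. Phys. 335 (2015).

\bibitem[MP]{MP} A. Moy, G. Prasad, Unrefined minimal $K$-types for $p$-adic groups, Invent. Math. 116 (1994).

\bibitem[Ri]{Ri} A. Riesen, Associated varieties of finite-group orbifolds, arXiv:2611.03611.

\end{thebibliography}

\end{document}
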